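\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,theorem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}{Remark}[section]
\newenvironment{proof}[1]{\begin{trivlist}\item[]{\em Proof of #1:}}{\hfill$\Box$\end{trivlist}}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{The shape of the first eigenfunction of a convex domain\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to dimensional constants, the size, orientation and position of the region where the first Dirichlet eigenfunction of a convex domain in $\R^n$ is comparable to its maximum. The answer involves only the first eigenvalues of lower dimensional cross-sections. This answers a question of Beck, \cite{B4}, and replaces his lower bound on the ratio of the $L^2$-norm to the $L^\infty$-norm by matching upper and lower bounds, which we also prove for higher eigenfunctions. Near the maximum we obtain a sharp lower bound on the concavity of the logarithm of the eigenfunction, and we show that the corresponding upper bound, which is known in the plane, fails for $n\geq6$. The main tool is a coupling of probability densities along which the Dirichlet energy is convex.
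\end{abstract}

\section{Introduction and statement of results}

Throughout, $\Omega\subset\R^n$ is a bounded, open, convex set, and $u>0$ is its first Dirichlet eigenfunction, with eigenvalue $\la$:
$$
\begin{cases}
(\Delta+\la)u=0 \text{ in }\Omega,\\
\phantom{(\Delta+\la)}u=0\text{ on }\pa\Omega.
\end{cases}
$$
Brascamp and Lieb, \cite{BL}, proved that $u$ is log-concave, and so the sets
\begin{align*}
\Omega_\tau=\{x\in\Omega: u(x)\geq\tau\norm{u}_{L^\infty(\Omega)}\},\qquad 0<\tau<1,
\end{align*}
are convex. When $\Omega$ is eccentric they can be far smaller than $\Omega$ and differently oriented. Our aim is to read off their shape from that of $\Omega$, with errors depending only on $n$.

The volume of $\Omega_{1/2}$ is comparable to $\norm{u}^2_{L^2(\Omega)}/\norm{u}^2_{L^\infty(\Omega)}$. Chiti, \cite{Ch}, bounded this ratio from below in terms of the inner radius, and van den Berg, \cite{vdB}, conjectured an improvement involving the diameter. The conjecture was proved in the plane by Georgiev, Mukherjee and Steinerberger, \cite{GMS}, and in general by Beck, \cite{B4}. If $N_1\geq\cdots\geq N_n$ are the axes of a John ellipsoid of $\Omega$, then Beck's theorem is
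\begin{align}\label{eqn:Beck}
\norm{u}_{L^2(\Omega)}\geq c_nN_n^{n/2}\prod_{j=1}^{n-1}(N_j/N_n)^{1/6}\norm{u}_{L^\infty(\Omega)}.
\end{align}
This has the right order for a thin sector, but not for a long box. In the plane, the right order for every domain is known from the work of Jerison, \cite{Je}, and Grieser and Jerison, \cite{GJ}, who describe $\Omega_{1/2}$ by a geometric length scale $L$. Beck found analogous scales for a class of planar Schr\"odinger operators, \cite{B1}, and for a class of flat three dimensional domains, \cite{B2}. In Question 4.3 of \cite{B4} he asks whether the geometry of $\Omega$ determines, in any dimension, the lengths and directions of the axes of a John ellipsoid of $\Omega_\tau$ for fixed $\tau$. To our knowledge this has remained open for every $n\geq3$.

We answer it with the following construction. If $W$ is a bounded, convex, relatively open subset of an affine subspace, let $\la(W)$ be its first Dirichlet eigenvalue in that subspace, with $\la(\text{point})=0$ and $\la(\emptyset)=\infty$. For a unit vector $e$ parallel to $W$, set
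\begin{align*}
\mu(t;e,W)=\la(W\cap\{x\cdot e=t\}),\qquad \mu^*(e;W)=\inf_t\mu(t;e,W),\qquad \mu^*(e)=\mu^*(e;\Omega).
\end{align*}

\begin{defn}\label{def:L}
Let $W_0=\Omega$. For $j=1,\ldots,n$ in turn, let $v_j$ be a unit vector parallel to $W_{j-1}$ which maximizes $\mu^*(\,\cdot\,;W_{j-1})$. Let $L_j>0$ be the number for which the interval
\begin{align*}
I_j=\{t:\mu(t;v_j,W_{j-1})\leq\mu^*(v_j;W_{j-1})+L_j^{-2}\}
\end{align*}
has length $L_j$. Let $t_j$ be the midpoint of $I_j$, and put $W_j=W_{j-1}\cap\{x\cdot v_j=t_j\}$. The set $W_n$ is a single point $x^*$, the $v_j$ are orthonormal, and we write
\begin{align*}
|x|_L=\Big(\sum_{j=1}^nL_j^{-2}(x\cdot v_j)^2\Big)^{1/2}.
\end{align*}
\end{defn}

A maximizer $v_j$ exists because $\mu^*$ is upper semicontinuous: a compactly supported test function on a cross-section stays inside the domain under a small rotation. Any maximizer may be used. The function $\mu$ is convex in $t$, by the convexity of the first eigenvalue under Minkowski combinations, \cite{BL}. The length of $\{\mu\leq\mu^*+s\}$ is therefore a positive, bounded, continuous, non-decreasing function of $s>0$, and so $L_j$ is well defined.

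\begin{thm}\label{thm:Main}
There are constants $c,C>0$, depending only on $n$, such that
\begin{align}\label{eqn:Main}
c\prod_{j=1}^nL_j^{1/2}\norm{u}_{L^\infty(\Omega)}\leq\norm{u}_{L^2(\Omega)}\leq C\prod_{j=1}^nL_j^{1/2}\norm{u}_{L^\infty(\Omega)},
\end{align}
and
\begin{align}\label{eqn:Main-point}
\{x:|x-x^*|_L\leq c\}\subset\Omega_c,\qquad u(x)\leq Ce^{-c|x-x^*|_L}\norm{u}_{L^\infty(\Omega)}\text{ for all }x\in\Omega.
\end{align}
Moreover, $L_{j+1}\leq CL_j$ and $cN_j^{1/3}N_n^{2/3}\leq L_j\leq CN_j$.
\end{thm}

The lower bounds on $L_j$ show that \eqref{eqn:Main} contains \eqref{eqn:Beck}. By \eqref{eqn:Main-point} and log-concavity, $\Omega_\tau$ contains a translate of $\{|x|_L\leq c_\tau\}$ and is contained in $\{|x-x^*|_L\leq C_\tau\}$. Thus, up to a bounded dilation, its John ellipsoid is the ellipsoid with axes $L_jv_j$, which answers Beck's question.

The proof rests on a two-sided estimate for each directional derivative.

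\begin{thm}\label{thm:gradient}
For every unit vector $e$, the quantity $Q(e)=\norm{\pa_eu}^2_{L^2(\Omega)}/\norm{u}^2_{L^2(\Omega)}$ satisfies
\begin{align}\label{eqn:virial}
Q(e)\leq\la-\mu^*(e)\leq3Q(e),
\end{align}
and the constants $1$ and $3$ are optimal for each $n\geq2$. If $\ell(e)$ is the length of the longest chord of $\Omega_{1/2}$ parallel to $e$, then $Q(e)$, $\ell(e)^{-2}$ and $|e|_L^2$ are comparable, with constants depending only on $n$.
\end{thm}

The first inequality in \eqref{eqn:virial} is Proposition 2.2 of \cite{B4}, where upper bounds on $Q$ are used to show that $\Omega_{1/2}$ is large. What is new is that both of these steps can be reversed. The same length scales also govern the higher eigenvalues $\la_m$ and eigenfunctions $u_m$.

\begin{thm}\label{thm:higher}
For each $m\geq2$, the estimate \eqref{eqn:Main} holds with $u_m$ in place of $u$, and $\la_m-\la$ is comparable to $L_1^{-2}$. The constants depend only on $m$ and $n$.
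\end{thm}

In particular \eqref{eqn:Beck} extends to every eigenfunction. We also obtain the order of the fundamental gap of each convex domain, which can be much larger than the bound $3\pi^2/\mathrm{diam}(\Omega)^2$ of Andrews and Clutterbuck, \cite{AC}.

In the plane, Beck, \cite{B3}, showed that $\Omega_{1-\eps}$ is comparable to $\sqrt\eps\,\Omega_{1/2}$ uniformly as $\eps\to0$, and asked to what extent this persists in higher dimensions. One inclusion always does, and the other does not.

\begin{thm}\label{thm:Hessian}
Let $x_0$ be the point where $u$ attains its maximum.
\begin{enumerate}
\item[(i)] There are $c,C>0$, depending only on $n$, such that $-\pa_h^2\log u\geq c|h|_L^2$ on $\Omega_{1/2}$ for all $h\in\R^n$. Hence $\Omega_{1-\eps}\subset\{|x-x_0|_L\leq C\sqrt\eps\}$ for $0<\eps\leq\frac12$.
\item[(ii)] If $n\geq6$, then for every $\gamma>0$ there are a convex domain $\Omega\subset\R^n$ and $\eps\in(0,\frac12)$ such that $\Omega_{1-\eps}$ contains no translate of $\{|x|_L\leq\gamma\sqrt\eps\}$. Hence there is no bound $-\pa_h^2\log u\leq C_n|h|_L^2$ on $\Omega_{1/2}$.
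\end{enumerate}
\end{thm}

We do not know whether such an upper bound holds for $3\leq n\leq5$.

In Section \ref{sec:gradient} we couple $u^2$ to a second density by running two diffusions with the same noise, and deduce \eqref{eqn:virial}. The idea of averaging diffusions with a common noise, and using the convexity of a quadratic cost, comes from Borell's approach to Brunn--Minkowski inequalities, \cite{Bor}. Here we keep the remainder term, and we allow the second density to live on a cross-section. In Section \ref{sec:shape} the remainder term is used to compare $Q$ with the shape of $\Omega_{1/2}$. Theorem \ref{thm:Main} is proved in Section \ref{sec:L2} by induction on the dimension, and Theorems \ref{thm:higher} and \ref{thm:Hessian} are proved in Sections \ref{sec:higher} and \ref{sec:max}. Section \ref{sec:2d} discusses the planar case and examples, including the optimality in \eqref{eqn:virial}.

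\begin{rem}
From now on $\norm{\cdot}$ is the $L^2$-norm, $\norm{u}=1$, and functions in $H^1_0$ are extended by zero. The letters $c,C$ denote positive constants which depend only on $n$ and on any parameters shown as subscripts, and $A\sim B$ means $cA\leq B\leq CA$. We extend $Q$ to the quadratic form $Q(h)=\norm{\pa_hu}^2$ on $\R^n$.
\end{rem}

\section{Gradient bounds from cross-sections}\label{sec:gradient}

For $g\in H^1_0(\Omega)$, write $\Ex(g)=\norm{\nabla g}^2-\la\norm{g}^2\geq0$. Let $\R^n=E\oplus F$ be an orthogonal splitting with $F\neq\{0\}$, with projections $P_E,P_F$ and partial gradients $\nabla_E,\nabla_F$. Set
\begin{align*}
T=\norm{\nabla_Eu}^2,\qquad \mu_E^*=\inf_{y\in E}\la(\Omega\cap(y+F)).
\end{align*}
Fix a non-empty cross-section $\omega=\Omega\cap(y+F)$ and a function $f\in H^1_0(\omega)$ with $\norm{f}=1$, the norms of $f$ being taken on $\omega$. We allow $E=\{0\}$, in which case $\omega=\Omega$ and $T=0$.

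\begin{prop}\label{prop:coupling}
There is a pair of random points $X\in\Omega$, $Y\in\omega$, with densities $u^2$ and $f^2$, with the following property. For each $\theta\in(0,1)$, the point $X_\theta=(1-\theta)X+\theta Y$ has a density $g_\theta^2$, where $0\leq g_\theta\in H^1_0(\Omega)$, and for every unit vector $e\in F$,
\begin{align}\label{eqn:coupling}
(1-\theta)^2\norm{\nabla_Eg_\theta}^2+\norm{\nabla_Fg_\theta}^2\leq\la+\theta\big(\norm{\nabla f}^2-\la+T\big)-\theta(1-\theta)\big(\norm{\pa_eu}-\norm{\pa_ef}\big)^2.
\end{align}
\end{prop}

We will use the following theorem of Bogachev and R\"ockner, \cite{BR}. Suppose that $\nu$ is a probability measure on $\R^n$, that $b\in L^2(\nu;\R^n)$, and that $\int(\Delta\phi+2b\cdot\nabla\phi)\ud\nu=0$ for all $\phi\in C_c^\infty(\R^n)$. Then $\nu$ has a density $G^2$, with $0\leq G\in H^1(\R^n)$ and $\norm{\nabla G}^2\leq\int|b|^2\ud\nu$.

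\begin{proof}{Proposition \ref{prop:coupling}}
We may assume that $y=0$ and $f\geq0$. Let $u_\eps^2$ and $f_\eps^2$ be the convolutions of $u^2$ and $f^2$ with the Gaussian densities of covariance $\eps I$ on $\R^n$ and on $F$. Cauchy--Schwarz gives $\norm{\pa_hu_\eps}\leq\norm{\pa_hu}$ for each $h$. Since $u_\eps\to u$ in $L^2$, it follows that $\norm{\pa_hu_\eps}\to\norm{\pa_hu}$, and likewise for $f$. The Hessian of $\log u_\eps^2$ is $-\eps^{-1}I$ plus $\eps^{-2}$ times the covariance of a probability measure on the bounded set $\Omega$. Thus $\xi=\nabla\log u_\eps$ is globally Lipschitz, and so is $\zeta=\nabla_F\log f_\eps$.

With a single Brownian motion $B$ in $\R^n$, consider the system
\begin{align*}
\mathrm{d}X=2\xi(X)\ud t+\sqrt2\ud B,\qquad \mathrm{d}Y=2\zeta(Y)\ud t+\sqrt2P_F\ud B
\end{align*}
on $\R^n\times F$. The first equation preserves the density $u_\eps^2$, and the second preserves $f_\eps^2$. If we start from their product, the time averages of the joint law have fixed marginals and so are tight. By the Krylov--Bogoliubov argument, a limit point $\pi_\eps$ is an invariant measure, and it has the same marginals. We run the system from $\pi_\eps$.

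The stationary process $Z=P_EX+(1-\theta)P_FX+\theta Y$ satisfies $\mathrm{d}Z=2b\ud t+\sqrt2\ud B$, where
\begin{align*}
b=P_E\xi(X)+(1-\theta)P_F\xi(X)+\theta\zeta(Y).
\end{align*}
By It\^o's formula, the theorem quoted above applies to the law of $Z$, with the vector field $\mathbb{E}[b\,|\,Z]$. So $Z$ has a density $G^2$ with
\begin{align*}
\norm{\nabla G}^2\leq\mathbb{E}|b|^2=\norm{\nabla_Eu_\eps}^2+(1-\theta)\norm{\nabla_Fu_\eps}^2+\theta\norm{\nabla f_\eps}^2-\theta(1-\theta)\mathbb{E}|P_F\xi(X)-\zeta(Y)|^2.
\end{align*}
By the triangle inequality for the $e$-components, the last expectation is at least $(\norm{\pa_eu_\eps}-\norm{\pa_ef_\eps})^2$. The point $X_\theta$ is the image of $Z$ under the linear map $(1-\theta)P_E+P_F$. Its density $g_{\theta,\eps}^2$ therefore satisfies
\begin{align*}
(1-\theta)^2\norm{\nabla_Eg_{\theta,\eps}}^2+\norm{\nabla_Fg_{\theta,\eps}}^2=\norm{\nabla G}^2.
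\end{align*}

Finally let $\eps\to0$ along a sequence for which $\pi_\eps$ converges weakly, and let $(X,Y)$ have the limit law. For fixed $\theta$ the functions $g_{\theta,\eps}$ are bounded in $H^1(\R^n)$. By Rellich's theorem, the square of any weak limit $g_\theta$ is the density of $X_\theta$. As $\Omega$ is convex, $g_\theta$ vanishes outside $\overline\Omega$ and so lies in $H^1_0(\Omega)$. Weak lower semicontinuity and $\norm{\nabla_Fu}^2=\la-T$ give \eqref{eqn:coupling}.
\end{proof}

\begin{prop}\label{prop:stability}
We have $T\leq\la-\mu_E^*\leq3T$, and for every unit vector $e\in F$,
\begin{align}\label{eqn:stab}
\big(\norm{\pa_eu}-\norm{\pa_ef}\big)^2\leq\norm{\nabla f}^2-\la+3T.
\end{align}
If $T\leq\kappa$ and $\norm{\nabla f}^2\leq\la+\kappa$, then also
\begin{align}\label{eqn:excess}
\Ex(g_\theta)\leq12\,\theta(1-\theta)^{-2}\kappa.
\end{align}
\end{prop}

\begin{proof}{Proposition \ref{prop:stability}}
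Since $1-(1-\theta)^2\leq2\theta$, the estimate \eqref{eqn:coupling} gives
\begin{align}\label{eqn:stab1}
0\leq\theta^{-1}\Ex(g_\theta)\leq\norm{\nabla f}^2-\la+T+2\norm{\nabla_Eg_\theta}^2-(1-\theta)\big(\norm{\pa_eu}-\norm{\pa_ef}\big)^2.
\end{align}
It also gives $\norm{\nabla g_\theta}^2\to\la$ as $\theta\to0$. As $\la$ is simple and $g_\theta\geq0$, this forces $g_\theta\to u$ in $H^1_0(\Omega)$, and \eqref{eqn:stab1} becomes \eqref{eqn:stab} in the limit. Taking the infimum over $\omega$ and $f$ in \eqref{eqn:stab} shows that $\la-\mu_E^*\leq3T$.

Integrating over cross-sections, we have $\norm{\nabla_Fg}^2\geq\mu_E^*\norm{g}^2$ for all $g\in H^1_0(\Omega)$. With $g=u$ this is $T\leq\la-\mu_E^*$. With $g=g_\theta$ it gives $\norm{\nabla_Fg_\theta}^2\geq\la-3\kappa$, and then $(1-\theta)^2\norm{\nabla_Eg_\theta}^2\leq5\kappa$ by \eqref{eqn:coupling}. Inserting this in \eqref{eqn:stab1} proves \eqref{eqn:excess}.
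\end{proof}

The case $E=\R e$ is \eqref{eqn:virial}, which is trivial when $n=1$. The case $E=\{0\}$ says that a function of nearly minimal energy divides that energy among the directions in nearly the same way as $u$ does:
\begin{align}\label{eqn:S}
\Big|\norm{\pa_eg}-Q(e)^{1/2}\norm{g}\Big|\leq\Ex(g)^{1/2}\qquad\text{for all }g\in H^1_0(\Omega),\ |e|=1.
\end{align}

\section{The shape of the superlevel sets}\label{sec:shape}

By John's lemma, \cite{Jo}, after a rigid motion there are $M_1\geq\cdots\geq M_n>0$ such that
\begin{align*}
\{|x|_M\leq1\}\subset\Omega_{1/2}\subset\{|x|_M\leq n\},\qquad\text{where }|x|_M^2=\sum_{j=1}^nx_j^2/M_j^2.
\end{align*}
We keep these coordinates, with basis $e_1,\ldots,e_n$. The function $w=-\log(u/\norm{u}_{L^\infty})$ is convex, non-negative, and vanishes at $x_0$. Hence
\begin{align}\label{eqn:levels}
\Omega_\tau\subset x_0+\log_2(1/\tau)\,(\Omega_{1/2}-x_0)\qquad\text{for }\tau\leq\tfrac12,
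\end{align}
and so, as in Lemma 3.1 of \cite{B4},
\begin{align}\label{eqn:decay}
u(x)\leq Ce^{-c|x|_M}\norm{u}_{L^\infty},\qquad \norm{u}_{L^\infty}^2\prod_{j=1}^nM_j\sim1,\qquad\int_{|x|_M\geq r}u^2\ud x\leq Ce^{-cr}.
\end{align}
We also recall the ground state representation. For Lipschitz $\chi$ and $g\in H^1_0(\Omega)$,
\begin{align}\label{eqn:ground}
\Ex(\chi u)=\norm{u\nabla\chi}^2,\qquad\norm{\nabla g+g\nabla w}^2\leq\Ex(g).
\end{align}
The identity comes from testing the equation against $\chi^2u$. The inequality is the case $\chi=g/u$ when $g\in C_c^\infty(\Omega)$, and follows in general from Fatou's lemma.

\begin{prop}\label{prop:shape}
For all $h\in\R^n$ we have $Q(h)\sim|h|_M^2$.
\end{prop}

\begin{proof}{Proposition \ref{prop:shape}}
The lower bound is the uncertainty principle. With $l(x)=\sum_jh_jx_j/M_j^2$, an integration by parts and \eqref{eqn:decay} give
\begin{align*}
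|h|_M^2=-2\int_\Omega l\,u\,\pa_hu\ud x\leq C|h|_MQ(h)^{1/2}.
\end{align*}

For the upper bound it is enough to show that $Q(e_k)\leq CM_k^{-2}$ for each $k$. We use downward induction, and so assume this for all $j>k$, which is no assumption when $k=n$. For such $j$ we apply \eqref{eqn:S} to $g=x_ju$, for which $\Ex(g)=1$ and $\norm{g}\leq CM_j$. This gives $\norm{\pa_j(x_ju)}\leq C$, and hence
\begin{align}\label{eqn:weighted}
\norm{x_j\pa_ju}\leq C\qquad\text{for }j>k.
\end{align}

Write $x=y+z$, with $y$ in the span of $e_1,\ldots,e_k$ and $z$ orthogonal to it. If $x\in\Omega$ and $|y|_M\leq\frac12$, then both points $p^\pm=y\pm\frac12M_ke_k$ lie in $\Omega_{1/2}$. By convexity, $\nabla w(x)\cdot(p^\pm-x)\leq w(p^\pm)-w(x)\leq1$. In other words $\frac12M_k|\pa_kw|\leq1+z\cdot\nabla w$, and multiplying by $u$ we obtain
\begin{align}\label{eqn:convex}
M_k|\pa_ku|\leq2u+2\sum_{j>k}|x_j\pa_ju|\qquad\text{where }|y|_M\leq\tfrac12.
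\end{align}
Now let $\chi=(1-2|y|_M)_+$ and $g=\chi u$. Since $|\nabla\chi|\leq2/M_k$, we have $\Ex(g)\leq4M_k^{-2}$. By \eqref{eqn:weighted} and \eqref{eqn:convex} we have $\norm{\pa_kg}\leq C/M_k$, and by \eqref{eqn:decay} we have $\norm{g}\geq c$. A second application of \eqref{eqn:S} gives $Q(e_k)^{1/2}\leq C/M_k$.
\end{proof}

Since $2\leq\ell(e)|e|_M\leq2n$, this proves that $Q(e)\sim\ell(e)^{-2}$. It also shows that
\begin{align*}
a:=\min_{|e|=1}Q(e)\sim M_1^{-2}.
\end{align*}
Every log-concave probability measure $\nu$ satisfies $\mathrm{Var}_\nu(\chi)\leq C\int|x|^2\ud\nu\int|\nabla\chi|^2\ud\nu$, \cite{KLS}, \cite{Bob}. Taking $\mathrm{d}\nu=u^2\ud x$ and $\chi=g/u$, first for $g\in C_c^\infty(\Omega)$, we obtain
\begin{align}\label{eqn:gap}
ca\big(\norm{g}^2-\langle g,u\rangle^2\big)\leq\Ex(g)\qquad\text{for }g\in H_0^1(\Omega).
\end{align}
We use this to show that a function of low energy, on $\Omega$ or on a cross-section, has most of its mass near $\Omega_{1/2}$.

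\begin{lem}\label{lem:local}
In the setting of Proposition \ref{prop:coupling}, suppose that $T\leq Ra$ and $\norm{\nabla f}^2\leq\la+Ra$, where $R\geq1$. Then $\Pb(|Y|_M>C_\eta R)\leq\eta$ for each $\eta\in(0,1)$.
\end{lem}

\begin{proof}{Lemma \ref{lem:local}}
Since $0\leq\langle g_\theta,u\rangle\leq1$, the estimates \eqref{eqn:gap} and \eqref{eqn:excess} give $\norm{g_\theta-u}^2\leq C\theta R$ for $\theta\leq\frac12$. Take $\theta=c\eta/R$, so that this is at most $\eta/8$. By \eqref{eqn:decay} there is $r=r(\eta,n)$ with $\Pb(|X|_M>r)\leq\eta/4$. As $g_\theta^2\leq2u^2+2(g_\theta-u)^2$, we also have $\Pb(|X_\theta|_M>r)\leq3\eta/4$. Outside these two events, $\theta|Y|_M\leq|X_\theta|_M+|X|_M\leq2r$.
\end{proof}

\section{Two-sided bounds on the $L^2(\Omega)$-norm of the eigenfunction}\label{sec:L2}

To prove Theorem \ref{thm:Main} we compare $u$ with the first eigenfunction of a suitable cross-section.

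\begin{lem}\label{lem:section}
Let $n\geq2$, let $v$ be a unit vector with $Q(v)\leq3a$, and let $\omega=\Omega\cap\{x\cdot v=t\}$ satisfy $\la(\omega)\leq\la+9a$. Let $\omega_\tau$ and $Q_\omega$ be the superlevel sets and the quadratic form of the normalized first eigenfunction $\psi$ of $\omega$. Then, for $\tau\leq\frac12$ and $0<\eps\leq1$:
\begin{enumerate}
\item[(a)] $\omega_\tau\subset\{|x|_M\leq C_\tau\}$;
\item[(b)] $Q_\omega(h)\sim Q(h)$ for all $h$ orthogonal to $v$;
\item[(c)] $\omega_\tau\subset\Omega_\sigma+\{|x|_M\leq\eps\}$, for some $\sigma>0$ depending only on $n,\tau,\eps$.
\end{enumerate}
\end{lem}

\begin{proof}{Lemma \ref{lem:section}}
We use Proposition \ref{prop:coupling} with $E=\R v$ and $f=\psi$. For $p\in\omega_\tau$ and $0<s\leq1$, the set $S(p,s)=(1-s)p+s\,\omega_{1/2}$ lies in $\omega_\tau$. By \eqref{eqn:decay} for the domain $\omega$,
\begin{align}\label{eqn:mass}
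\Pb(Y\in S(p,s))\geq c\tau^2s^{n-1}.
\end{align}

(a) Let $p$ maximize $|\cdot|_M$ on $\omega_{1/2}$. On $S(p,\frac14)$ we have $|x|_M\geq\frac12|p|_M$, so \eqref{eqn:mass} and Lemma \ref{lem:local} give $|p|_M\leq C$. Smaller values of $\tau$ follow from \eqref{eqn:levels} for $\omega$.

(b) For a unit vector $e\perp v$, \eqref{eqn:stab} gives $Q_\omega(e)^{1/2}\leq Q(e)^{1/2}+(18a)^{1/2}\leq CQ(e)^{1/2}$. Conversely, by Proposition \ref{prop:shape} for $\omega$, the set $\omega_{1/2}$ has a chord parallel to $e$ of length at least $cQ_\omega(e)^{-1/2}$. By (a) this forces $Q_\omega(e)\geq c|e|_M^2\geq cQ(e)$.

(c) In this part constants may depend on $\tau$ and $\eps$. Fix $p\in\omega_\tau$ and let $U=\{x\in\Omega:|x-p|_M\leq\eps\}$. By (a) and \eqref{eqn:mass}, $\Pb(|Y-p|_M\leq\eps/2)\geq\eta$ for some constant $\eta>0$. Choose a constant $r$ with $\Pb(|X|_M>r)\leq\eta/2$, and then a constant $\theta<1$ with $(1-\theta)(r+C_\tau)\leq\eps/2$. With $g=g_\theta$ we obtain
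\begin{align*}
\int_Ug^2\ud x=\Pb(X_\theta\in U)\geq\eta/2.
\end{align*}
By \eqref{eqn:excess}, $\Ex(g)\leq Ca$. So \eqref{eqn:ground}, \eqref{eqn:S} and Proposition \ref{prop:shape} give
\begin{align*}
\norm{g\,\pa_jw}\leq\norm{\pa_jg}+\Ex(g)^{1/2}\leq Q(e_j)^{1/2}+2\Ex(g)^{1/2}\leq C/M_j.
\end{align*}
On $U$, convexity gives $0\leq w\leq w(0)+x\cdot\nabla w\leq1+C\sum_jM_j|\pa_jw|$. Therefore $\int_Uw^2g^2\ud x\leq C$, and $w\leq C$ at some point of $U$.
\end{proof}

\begin{proof}{Theorem \ref{thm:Main}}
We show by induction on $n$ that
\begin{align}\label{eqn:induction}
Q(h)\sim|h|_L^2,\qquad\{|x-x^*|_L\leq c\}\subset\Omega_c.
\end{align}
When $n=1$, the domain is an interval of length $L_1$ with midpoint $x^*$, and both claims are clear. Let $n\geq2$, and write $\mu(t)=\mu(t;v_1,\Omega)$, $\mu^*=\mu^*(v_1)$ and $\delta=\la-\mu^*$. By \eqref{eqn:virial} and the choice of $v_1$,
\begin{align}\label{eqn:v1}
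a\leq Q(v_1)\leq\delta\leq3a.
\end{align}

We first identify $L_1$. Let $q(t)$ be the integral of $u^2$ over $\{x\cdot v_1=t\}$. Then
\begin{align*}
\int(\mu(t)-\mu^*)q(t)\ud t\leq\delta,\qquad\max q\leq\tfrac12\int|q'|\ud t\leq Q(v_1)^{1/2}\leq\delta^{1/2}.
\end{align*}
At least half of the mass of $q$ thus lies where $\mu\leq\mu^*+2\delta$, and so
\begin{align}\label{eqn:length}
|\{t:\mu(t)\leq\mu^*+2\delta\}|\geq\tfrac12\delta^{-1/2}.
\end{align}
It follows that $L_1\geq\frac12\delta^{-1/2}$. For $t\in I_1$ we therefore have $\mu(t)\leq\mu^*+4\delta\leq\la+9a$, and Lemma \ref{lem:section} applies to the cross-section at $t$. By part (a), all of these cross-sections meet $\{|x|_M\leq C\}$, so that $L_1\leq CM_1$. Hence
\begin{align}\label{eqn:L1}
L_1\sim M_1\sim a^{-1/2}.
\end{align}

Next let $\omega=W_1$. Definition \ref{def:L} applied to $\omega$ produces the same $v_j,L_j$ for $j\geq2$, and the same point $x^*$. If $h=sv_1+h'$ with $h'\perp v_1$, then $Q(h)\geq as^2$ and $|Q(h)^{1/2}-Q(h')^{1/2}|\leq(3a)^{1/2}|s|$. Using part (b) of the lemma and the inductive hypothesis,
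\begin{align*}
Q(h)\sim as^2+Q(h')\sim L_1^{-2}s^2+Q_\omega(h')\sim|h|_L^2.
\end{align*}
This is the first claim in \eqref{eqn:induction}. In particular $|\cdot|_L\sim|\cdot|_M$.

By the inductive hypothesis, $\omega_c$ contains a disc $D=\{x^*+h':h'\perp v_1,\ |h'|_M\leq c\}$. Let $p^\pm$ be maximum points of the first eigenfunctions of the cross-sections at $t_1\pm L_1/4$. By part (a), $|x^*|_M$ and $|p^\pm|_M$ are at most $C$. The convex hull of $D$ and $p^\pm$ then contains a ball $\{|x-x^*|_M\leq2\eps\}$, with $\eps>0$ depending only on $n$. Indeed, suppose that $|h|_M\leq2\eps$ and, say, $h\cdot v_1\geq0$. Then $s=4(h\cdot v_1)/L_1\leq C\eps$ by \eqref{eqn:L1}, and
\begin{align*}
x^*+h=sp^++(1-s)(x^*+h'),\qquad\text{with }h'\perp v_1,\quad|h'|_M\leq C\eps.
\end{align*}
By part (c), there is a dimensional constant $\sigma>0$ such that the convex set $\Omega_\sigma+\{|x|_M\leq\eps\}$ contains $D$ and $p^\pm$, and hence contains this ball. Comparing support functions gives $\{|x-x^*|_M\leq\eps\}\subset\Omega_\sigma$, which completes the induction.

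Since $|\cdot|_L\sim|\cdot|_M$ and $|x^*|_M\leq C$, the estimates \eqref{eqn:Main} and \eqref{eqn:Main-point} now follow from \eqref{eqn:decay} and \eqref{eqn:induction}. We have $L_2^{-2}\sim Q(v_2)\geq a\sim L_1^{-2}$, and the same argument in $W_{j-1}$ gives $L_{j+1}\leq CL_j$. By the min-max principle, $L_j\sim M_j$, and $M_j\leq CN_j$ because $\Omega_{1/2}\subset\Omega$.

It remains to bound $L_j$ from below. Let $e$ be a unit vector in the span of the $j$ longest John axes of $\Omega$, so that $\Omega$ contains a segment $J$ of length $N_j$ parallel to $e$. For any cross-section $\omega$ orthogonal to $e$, the right cylinder $(1-\theta)\omega+\theta J$ lies in $\Omega$. Thus
\begin{align*}
\la\leq(1-\theta)^{-2}\mu^*(e)+\pi^2(\theta N_j)^{-2}.
\end{align*}
As $\mu^*(e)\leq\la\leq CN_n^{-2}$, the choice $\theta=\frac12(N_n/N_j)^{2/3}$ gives $Q(e)\leq\la-\mu^*(e)\leq CN_j^{-2/3}N_n^{-4/3}$, which is the derivative bound of \cite{B4}. It holds on a $j$-dimensional space, and so $L_j\geq cN_j^{1/3}N_n^{2/3}$ by min-max.
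\end{proof}

The first claim in \eqref{eqn:induction} also completes the proof of the estimates in Theorem \ref{thm:gradient}.

\section{Higher eigenfunctions}\label{sec:higher}

Let $p_t(x,y)$ be the Dirichlet heat kernel of $\Omega$. Up to a factor depending only on $t$, the function $e^{|x-y|^2/4t}p_t(x,y)$ is the probability that a Brownian bridge from $x$ to $y$ stays in $\Omega$. Since marginals of log-concave functions are log-concave (Pr\'ekopa's theorem, see \cite{BL}),
\begin{align}\label{eqn:bridge}
e^{|x-y|^2/4t}p_t(x,y)\text{ is log-concave in }(x,y).
\end{align}

\begin{proof}{Theorem \ref{thm:higher}}
By \eqref{eqn:gap}, $\la_m-\la\geq ca$. For the reverse bound we use the test functions $\chi_i(x_1)u$, where $\chi_1,\ldots,\chi_m$ are tent functions on $m$ disjoint intervals of length $M_1/m$ in $[-M_1/2,M_1/2]$. By \eqref{eqn:decay} and \eqref{eqn:ground} these give $\la_m-\la\leq C_ma$. The claim about eigenvalues follows from \eqref{eqn:L1}.

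Let $\norm{u_m}=1$. We must show that $\norm{u_m}_{L^\infty}$ is comparable to $\norm{u}_{L^\infty}$. By Lemma \ref{lem:local} with $E=\{0\}$, half of the mass of $u_m^2$ lies in a set of volume $C_m\prod_jM_j$. This gives $\norm{u_m}_{L^\infty}\geq c_m\norm{u}_{L^\infty}$.

For the upper bound we first count eigenvalues. Let $R\geq1$, and let $g$ be a normalized combination of eigenfunctions with eigenvalues at most $\la+Ra$. Half of the mass of $g^2$ lies in $\{|x|_M\leq CR\}$ by Lemma \ref{lem:local}, and $M_j\norm{\pa_jg}\leq CR^{1/2}$ by \eqref{eqn:S}. Cover this ellipsoid by at most $CR^{3n/2}$ disjoint boxes with sides $cR^{-1/2}M_j$. If $c$ is small, the Poincar\'e inequality shows that $g$ cannot have mean zero on every box. So there are at most $CR^{3n/2}$ such eigenvalues, and the function
\begin{align*}
H(x)=e^{\la/a}p_{1/a}(x,x)=\sum_{i\geq1}e^{-(\la_i-\la)/a}u_i(x)^2
\end{align*}
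satisfies $\int H\ud x\leq C$. By \eqref{eqn:bridge} it is log-concave, and $H\geq u^2$. For any $x\in\Omega$ we therefore have $H\geq\frac12H(x)^{1/2}\norm{u}_{L^\infty}$ on $\frac12(x+\Omega_{1/2})$, a set of volume comparable to $\norm{u}_{L^\infty}^{-2}$. Hence $H(x)^{1/2}\leq C\norm{u}_{L^\infty}$, and we conclude using $u_m^2\leq C_mH$.
\end{proof}

\section{Level sets near the maximum}\label{sec:max}

We begin with a Harnack inequality adapted to the scales $M_j$. Its proof applies the gradient estimate of Payne and Stakgold, \cite{PS}, to the marginals of $u^2$.

\begin{lem}\label{lem:Harnack}
We have $\Omega_{1/2}+\{|h|_M\leq c\}\subset\Omega_c$.
\end{lem}

\begin{proof}{Lemma \ref{lem:Harnack}}
Write $x=(y,z)\in\R^k\times\R^{n-k}$, and let $\rho(y)=(\int u(y,z)^2\ud z)^{1/2}$. This function is continuous, compactly supported and log-concave. Put $\kappa=\la-\mu_E^*$ with $E=\R^k$, or $\rho=u$ and $\kappa=\la$ if $k=n$. Propositions \ref{prop:stability} and \ref{prop:shape} give $\kappa\leq CM_k^{-2}$. Testing the equation against $\chi(y)u$, we find that as distributions
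\begin{align*}
\tfrac12\Delta\rho^2=\int|\nabla u|^2\ud z-\la\rho^2\geq|\nabla\rho|^2-\kappa\rho^2.
\end{align*}
So the convex function $\Psi=-\log\rho$ satisfies $\Delta\Psi\leq|\nabla\Psi|^2+\kappa$ where $\rho>0$. It is thus locally $C^{1,1}$ there, with $0\leq D^2\Psi\leq(|\nabla\Psi|^2+\kappa)I$. Consequently $(|\nabla\Psi|^2+\kappa)\rho^2$ is non-decreasing along the flow of $-\nabla\Psi$. Each trajectory stays in a compact sublevel set of $\Psi$, and $\nabla\Psi\to0$ along it. Therefore
\begin{align}\label{eqn:Payne}
|\nabla\rho|\leq\kappa^{1/2}\max\rho\leq CM_k^{-1}\max\rho.
\end{align}

Fix $x=(y,z)\in\Omega_{1/2}$. We show by downward induction on $k$ that $x+h\in\Omega_c$ whenever $|h|_M\leq c$ and $h$ is in the span of $e_k,\ldots,e_n$. Let $A=\norm{u}_{L^\infty}\prod_{j>k}M_j^{1/2}$. Then $\max\rho\leq CA$ by \eqref{eqn:decay}, and $\rho(y)\geq cA$ by the inductive hypothesis (trivially if $k=n$). By \eqref{eqn:Payne}, $\rho(y^\pm)\geq cA$ at $y^\pm=y\pm cM_ke_k$. Since \eqref{eqn:decay} also gives $\rho(y^\pm)^2\leq CA^2\max_zu(y^\pm,z)/\norm{u}_{L^\infty}$, there are points $p^\pm=(y^\pm,z^\pm)\in\Omega_c$, and $|p^\pm|_M\leq C$. As in the proof of Theorem \ref{thm:Main}, the convex hull of $p^\pm$ and the disc given by the inductive hypothesis contains the required disc of one dimension more.
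\end{proof}

Now set
\begin{align*}
K_t(x,y)=e^{\la t}p_t(x,y)u(y),\qquad P_t\phi(x)=u(x)^{-1}\int K_t(x,y)\phi(y)\ud y.
\end{align*}
Then $P_t1=1$, and $P_t$ is the semigroup of the diffusion $\mathrm{d}X=-2\nabla w(X)\ud t+\sqrt2\ud B$, which stays in $\Omega$ and preserves $u^2\ud x$.

\begin{lem}\label{lem:semigroup}
Fix $k$, and let $\phi(y)=(1+e^{-y_k/M_k})^{-1}$. For all $t>0$ and $h\in\R^n$, the following hold on $\Omega_{1/2}$:
\begin{enumerate}
\item[(a)] $|P_t\pa_h\phi|\geq c|h_k|/M_k$ and $|\pa_hP_t\phi|\leq C|h|_M$;
\item[(b)] $|\pa_hP_t\phi|\leq t^{-1/2}|h|$;
\item[(c)] $|\pa_hP_t\phi-P_t\pa_h\phi|^2\leq2tM_k^{-2}\,\pa_h^2w$.
\end{enumerate}
\end{lem}

\begin{proof}{Lemma \ref{lem:semigroup}}
(a) By \eqref{eqn:bridge} and Pr\'ekopa's theorem, $U(x,r)=\int_{y_k\geq rM_k}K_t(x,y)\ud y$ is log-concave in $(x,r)$. It satisfies $U\leq u$ and $\int U(x,r)u(x)\ud x=\int_{y_k\geq rM_k}u^2\ud y$. In particular $\int U(x,0)\ud x\geq c/\norm{u}_{L^\infty}$. Integrating $U(x,r)U(x',0)\leq U(\frac{x+x'}2,\frac r2)^2$ in $x'$ and using \eqref{eqn:decay}, we get
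\begin{align*}
U(x,r)\leq Ce^{-cr}\norm{u}_{L^\infty}\qquad\text{for }r>0.
\end{align*}
The same holds with $y_k$ replaced by $-y_k$. So if the diffusion starts in the set $\Omega_c$ of Lemma \ref{lem:Harnack}, then at each time it lies in $\{|y_k|\leq CM_k\}$ with probability at least $\frac12$. This gives the first estimate, and also a dimensional lower bound for $P_t\phi$ on that set. As $\phi$ is log-concave, so is $uP_t\phi$. Given $x\in\Omega_{1/2}$, the functions $\log u$ and $\log(uP_t\phi)$ are thus concave, with oscillation at most $C$ on $\{|x'-x|_M\leq c\}$. Their derivatives along $h$ at $x$ are bounded by $C|h|_M$, which gives the second estimate.

(b) Couple the diffusions started at $x$ and $x'$ by reflection, \cite{LR}. Since $w$ is convex, until they meet their distance is at most $|x-x'|+2\sqrt2\beta$, with $\beta$ a standard one dimensional Brownian motion. The probability that they have not met by time $t$ is therefore at most $|x-x'|/\sqrt{4\pi t}$. As $0\leq\phi\leq1$, the estimate follows.

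(c) We use the Pr\'ekopa--Leindler inequality as in \cite{Ma}. For $s\in\R$ and small $h$, let $f_\pm(y)=e^{\pm s\phi(y)}K_t(x\pm h,y\pm h)$. By \eqref{eqn:bridge} and $|\nabla\phi|\leq1/M_k$,
\begin{align*}
f_+(y)f_-(y')\leq\exp\Big(\frac{|s||y-y'|}{M_k}-\frac{|y-y'|^2}{8t}\Big)K_t\big(x,\tfrac{y+y'}2\big)^2\leq e^{2ts^2/M_k^2}K_t\big(x,\tfrac{y+y'}2\big)^2.
\end{align*}
Hence $\int f_+\int f_-\leq e^{2ts^2/M_k^2}u(x)^2$. Bounding each integral from below by Jensen's inequality gives
\begin{align*}
w(x+h)+w(x-h)-2w(x)\geq s\Big(P_t[\phi(\cdot-h)](x+h)-P_t[\phi(\cdot+h)](x-h)\Big)-2ts^2M_k^{-2}.
\end{align*}
We optimize in $s$, replace $h$ by $\eps h$, and let $\eps\to0$.
\end{proof}

\begin{proof}{Theorem \ref{thm:Hessian} (i)}
Let $\Lambda\geq1$, and apply Lemma \ref{lem:semigroup} with $t=\Lambda^2M_k^2$. Write $h=h'+h''$, where $h'$ consists of the first $k-1$ coordinates of $h$, so that $|h''|\leq M_k|h|_M$. We bound $\pa_{h'}P_t\phi$ by (a) and $\pa_{h''}P_t\phi$ by (b). Then (a) and (c) give, on $\Omega_{1/2}$,
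\begin{align*}
c\frac{|h_k|}{M_k}\leq C\sum_{i<k}\frac{|h_i|}{M_i}+\Lambda^{-1}|h|_M+\Lambda(2\pa_h^2w)^{1/2}.
\end{align*}
Using this for $k=1,\ldots,n$ in turn, we obtain $|h|_M\leq C\Lambda^{-1}|h|_M+C\Lambda(\pa_h^2w)^{1/2}$, with $C$ independent of $\Lambda$. The choice $\Lambda=2C$ gives $\pa_h^2w\geq c|h|_M^2\geq c|h|_L^2$. Integrating twice, $w(x)\geq c|x-x_0|_L^2$ on $\Omega_{1/2}$, and the inclusion follows.
\end{proof}

For part (ii), we put a small crease in a convex potential, and then realize this potential by a thin domain.

\begin{proof}{Theorem \ref{thm:Hessian} (ii)}
Let $d=n-2\geq4$, let $r>0$ be small, and put $N=r^{-(d+1)/2}$. Let $B$ be the unit ball of $\R^d$. For $y=(x_1,z)$ in $D=(-N,N)\times B$, define the convex potential
\begin{align*}
V(y)=\max\{|z|,\ r(1+|x_1|/N)\}\leq1.
\end{align*}
Let $\nu$ and $\varphi>0$ be the first Dirichlet eigenvalue and normalized eigenfunction of $-\Delta+V$ on $D$, so that $1<\la(B)\leq\nu\leq C$. Let $\nu_0$ and $\varphi_0$ be those of $-\Delta_z+|z|$ on $B$. The function $V-|z|$ lies between $0$ and $2r$, and vanishes for $|z|\geq2r$. The test function $\cos(\pi x_1/2N)\varphi_0(z)$ therefore gives
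\begin{align}\label{eqn:nu}
\nu-\nu_0\leq CN^{-2}+Cr^{d+1}\leq CN^{-2}.
\end{align}

The function $\varphi$ is log-concave, \cite{BL}, and even in $x_1$. So $q=-\pa_1\varphi\geq0$ for $x_1\geq0$. In the half ball $\{|y|<r,\ x_1>0\}$ we have $\pa_1V=r/N$, and by Harnack's inequality
\begin{align*}
-\Delta q=(\nu-V)q+(r/N)\varphi\geq c(r/N)\varphi(0).
\end{align*}
The function $x_1(r^2-|y|^2)$ vanishes on the boundary of the half ball, and its Laplacian is bounded in size by $Cr$. By the maximum principle, $q\geq cN^{-1}\varphi(0)x_1(r^2-|y|^2)$. Integrating along the $x_1$-axis,
\begin{align}\label{eqn:drop}
\varphi(re_1)\leq(1-2\eps)\varphi(0),\qquad\text{where }\eps=cr^4/N.
\end{align}

With $r$ fixed and $\delta>0$ small, let $H=1-\frac12\delta^2V$, and consider the convex domain
\begin{align*}
\Omega=\{(y,s)\in D\times\R:|s|<\tfrac\pi2\delta H(y)\}\subset\R^n.
\end{align*}
Its vertical segments have first eigenvalue $(\delta H)^{-2}$, which lies between $\delta^{-2}+V$ and $\delta^{-2}+V+C\delta^2$. The test function $\varphi(y)\cos(s/\delta H)$ shows that $\la\leq\delta^{-2}+\nu+o(1)$ as $\delta\to0$. Since $\mu^*(e_1)\geq\delta^{-2}+\nu_0$, Theorem \ref{thm:gradient} and \eqref{eqn:nu} give $|e_1|_L\leq C/N$ for small $\delta$.

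The function $\rho(y)=(\int u^2\ud s)^{1/2}\in H^1_0(D)$ satisfies $\int(|\nabla\rho|^2+V\rho^2)\ud y\leq\la-\delta^{-2}\leq\nu+o(1)$, and so $\rho\to\varphi$ in $L^2(D)$. The second eigenvalue of each vertical segment is at least $4\delta^{-2}$, and so the part of $u$ orthogonal to the first vertical modes has norm $O(\delta)$. Hence $\delta^{1/2}u(y,\delta s)$ converges in $L^2$ to $(2/\pi)^{1/2}\varphi(y)\cos s$ on $D\times(-\frac\pi2,\frac\pi2)$. By log-concavity the convergence is locally uniform. Thus, by \eqref{eqn:drop}, $re_1\notin\Omega_{1-\eps}$ for small $\delta$.

The set $\Omega_{1-\eps}$ is convex and symmetric about the origin. If it contains a translate of $\{|x|_L\leq\gamma\sqrt\eps\}$, then it contains this ellipsoid itself, and so
\begin{align*}
\gamma\leq\frac{r|e_1|_L}{\sqrt\eps}\leq\frac{C}{rN^{1/2}}=Cr^{(d-3)/4}.
\end{align*}
Since $d\geq4$, this fails when $r$ is small.
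\end{proof}

\section{The two-dimensional case and examples}\label{sec:2d}

When $n=2$, a cross-section of length $h$ has eigenvalue $\pi^2/h^2$. The direction $v_2$ is then one in which the longest chord of $\Omega$ is as short as possible, and this is a direction of minimal width. Scale this width to be $1$, and let $h(t)$ be the length of the cross-section at $x\cdot v_1=t$. Jerison's scale $L$ is the largest number such that $h\geq1-L^{-2}$ on an interval of length $L$. Since $h$ is concave, $L_1\sim L$ and $L_2\sim1$, and Theorem \ref{thm:Main} recovers the description of $\Omega_{1/2}$ in \cite{Je}, \cite{GJ}.

Planar domains also show that the constants in \eqref{eqn:virial} are optimal. A rectangle gives equality on the left. For the right, let $\delta(N)=\la-\mu^*(e_1)=\la-\pi^2$ for the triangle $\{x_1>0,\ 0<x_2<1-x_1/N\}$. Rescaling $x_1$ and differentiating the simple eigenvalue $\la$ gives $N\delta'(N)=-2Q(e_1)$. If \eqref{eqn:virial} held with $\gamma$ in place of $3$, we would have $\delta(N)\leq\delta(1)N^{-2/\gamma}$ for $N\geq1$. But the proof of \eqref{eqn:length} applies to any direction, and here gives $N\delta/\pi^2\geq\frac12\delta^{-1/2}$, that is, $\delta(N)\geq cN^{-2/3}$. Hence $\gamma\geq3$. Taking products with a cube gives the same conclusions for all $n\geq2$.

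For $n\geq3$, the eigenvalues in Definition \ref{def:L} cannot be replaced by the widths of the cross-sections. Consider, for large $N$, the tetrahedron
\begin{align*}
\{x\in\R^3:|x_2|<1+x_1/N,\ |x_3|<1-x_1/N\}.
\end{align*}
By symmetry $Q$ is diagonal, and $Q(e_1)\leq CN^{-2/3}$ is its smallest entry. So $e_1$ satisfies \eqref{eqn:v1}, which is the only property of $v_1$ that we used. The width of the cross-section at $x_1=t$ falls off linearly in $|t|$, which would suggest the scale $N^{1/3}$. However,
\begin{align*}
\mu(t)=\tfrac{\pi^2}4\big((1+t/N)^{-2}+(1-t/N)^{-2}\big)
\end{align*}
has a quadratic minimum. Thus $L_1\sim N^{1/2}$ and $\norm{u}_{L^2(\Omega)}\sim N^{1/4}\norm{u}_{L^\infty(\Omega)}$, while \eqref{eqn:Beck} gives only the factor $N^{1/6}$.

Theorem \ref{thm:Main} describes each fixed level in every dimension. For levels tending to the maximum, \cite{B3} and Theorem \ref{thm:Hessian} leave three dimensions undecided.

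\begin{ques}
Let $3\leq n\leq5$. Is there a constant $c>0$ such that $\{|x-x_0|_L\leq c\sqrt\eps\}\subset\Omega_{1-\eps}$ for all convex $\Omega\subset\R^n$ and all $0<\eps\leq\frac12$?
\end{ques}

\end{document}
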